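\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Failure of Diophantine localization on the strip]{Failure of Anderson localization on the strip for analytic potentials with Diophantine frequency and positive Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
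We consider the operators $(H\phi)_n=\phi_{n+1}+\phi_{n-1}+\lambda V(x+n\alpha)\phi_n$ on $\ell^2(\Z,\C^4)$, where $V$ is one explicit Hermitian trigonometric polynomial of degree two. For every Diophantine $\alpha$ we find arbitrarily large couplings $\lambda$ at which no Lyapunov exponent vanishes at any energy, transport is at most polylogarithmic, and the spectrum is purely singular continuous for every phase $x$. These couplings are Baire generic in a closed set of asymptotic density one. Thus localization at a fixed Diophantine frequency, which holds for all scalar analytic one-frequency potentials with positive Lyapunov exponent, fails on the strip, even at large coupling.
\end{abstract}

\maketitle

\section{Introduction}

For scalar one-frequency Schr\"odinger operators with analytic potentials, a Diophantine frequency and a positive Lyapunov exponent force Anderson localization for almost every phase \cite{GJ}. For matrix-valued potentials, that is, on a strip, the general localization theorems \cite{BJ,Kl,HS} first discard a null set of frequencies, about which they give no arithmetic information. This leaves the question whether a Diophantine condition is sufficient on the strip as well. In this paper we show that it is not. A single potential gives a counterexample at every Diophantine frequency, and localization fails completely: there is no eigenvalue for any phase.

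Let $\T=\R/\Z$ and let $V$ be an analytic function on $\T$ with values in the Hermitian $d\times d$ matrices. The operator on $\ell^2(\Z,\C^d)$ is
\begin{equation}\label{H}
(H_{\lambda,\alpha,x}\phi)_n=\phi_{n+1}+\phi_{n-1}+\lambda V(x+n\alpha)\phi_n,
\end{equation}
with coupling $\lambda>0$, frequency $\alpha\in(0,1)$ and phase $x\in\T$. Its Lyapunov exponents are $\pm L_1(E),\dots,\pm L_d(E)$, where $L_1\ge\dots\ge L_d\ge0$, see (\ref{lyap}). Anderson localization means pure point spectrum with exponentially decaying eigenfunctions. We write $\alpha\in DC(\gamma,\tau)$ if
\[
\|k\alpha\|_{\T}\ge\gamma|k|^{-\tau}\quad\text{for all }k\in\Z\setminus\{0\},
\]
and call $\alpha$ Diophantine if this holds for some $\gamma>0$, $\tau\ge1$.

For $d=1$, Eliasson \cite{E1} proved pure point spectrum for a.e.\ phase when $V$ is nonconstant, $\alpha$ is Diophantine and $\lambda$ is large. Exponential decay in this regime was obtained in \cite{CSZ}. Jitomirskaya \cite{J} proved localization for the supercritical almost Mathieu operator at every Diophantine frequency and a.e.\ phase. Bourgain and Goldstein \cite{BG} showed that for a general analytic potential and a fixed phase, positivity of the Lyapunov exponent implies localization for a.e.\ frequency. Recently Ge and Jitomirskaya \cite{GJ} proved localization in the region $L_1>0$ for every analytic potential, every Diophantine frequency, and all phases outside a set of Hausdorff dimension zero.

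For $d>1$, localization for a.e.\ frequency was proved at large coupling by Bourgain and Jitomirskaya \cite{BJ} and by Klein \cite{Kl}, and under the sole assumption $L_d\ge\mathrm{const}>0$ by Han and Schlag \cite{HS}. The last paper also has results at a fixed Diophantine frequency, under symmetry assumptions and a bound on the acceleration.

We now define our potential. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, let $\beta=\sigma_1-\sigma_2$, and set, on $\C^4=\C^2\otimes\C^2$,
\begin{equation}\label{V}
V(x)=(\sigma_1\cos2\pi x+\sigma_3\sin2\pi x)\otimes(\sigma_1+\beta\cos2\pi x)+(\sigma_2\otimes\beta)\sin2\pi x .
\end{equation}
From now on $V$ is given by (\ref{V}), and $\lambda_0=10^8$. The first theorem says that the operators have the features that usually accompany localization.

\begin{thm}\label{hyp}
Let $\lambda\ge\lambda_0$.
\begin{enumerate}
\item For all $\alpha$ and all $E\in\R$ we have $L_4(E)\ge\ln(\lambda/343)$.
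\item Let $\alpha\in DC(\gamma,\tau)$ and $p>0$. There is $C$ such that for all $x\in\T$, all $t\ge2$ and all unit vectors $\phi$ supported at the site $0$,
\[
\sum_n(1+|n|)^p\,\|(e^{-itH_{\lambda,\alpha,x}}\phi)_n\|^2\le C(\ln t)^{\tau p}.
\]
\end{enumerate}
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Let $\alpha$ be Diophantine. There are a closed set $K_\alpha\subset[\lambda_0,\infty)$ without isolated points, satisfying
\begin{equation}\label{density}
\mathrm{Leb}\big([\Lambda,2\Lambda]\setminus K_\alpha\big)\le C(\alpha)\quad\text{for all }\Lambda\ge\lambda_0,
\end{equation}
and a dense $G_\delta$ subset $S_\alpha$ of $K_\alpha$, such that $H_{\lambda,\alpha,x}$ has purely singular continuous spectrum for every $\lambda\in S_\alpha$ and every $x\in\T$.
\end{thm}

In particular $S_\alpha\cap[\Lambda,2\Lambda]$ is uncountable for all large $\Lambda$. Taking direct sums with supercritical almost Mathieu operators, we obtain

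\begin{cor}
For every $d\ge4$ and every Diophantine $\alpha$ there is an operator (\ref{H}) with a trigonometric polynomial potential and $\inf_EL_d(E)>0$ that has nonempty singular continuous spectrum for every phase.
\end{cor}

\begin{rem}
By Theorem \ref{hyp} and \cite[Theorem 1.1]{HS}, for each $\lambda\ge\lambda_0$ and each $x$ our operator has Anderson localization for a.e.\ $\alpha$. Theorem \ref{main} shows that every Diophantine number, for instance the golden mean, is in the exceptional set for some arbitrarily large $\lambda$. So the theorems of \cite{Kl,HS} cannot hold on any full measure set of frequencies that is independent of the operator.
\end{rem}

\begin{rem}
The matrices $V(x)$ commute with the antiunitary involution $w\mapsto(\sigma_2\otimes\sigma_2)\bar w$, so they are real symmetric in a fixed orthonormal basis. Their eigenvalues are $\pm(3+2\sqrt2\cos2\pi(x\pm\frac18))^{1/2}$. None is constant, but they are translates of each other in pairs. We do not decide the cases $d=2,3$, or the case of diagonal potentials with constant transverse hopping.
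\end{rem}

The familiar causes of singular continuous spectrum at positive Lyapunov exponent are Liouville frequencies and exceptional phases. Here the cause is different. The potential is built so that the Aubry dual eigenvalue equation factors into a real $2\times2$ cocycle and an $\SU$ cocycle \emph{that does not depend on the energy}. Any eigenfunction, at any phase and energy, would give a measurable invariant line for the latter.

The main work is to find couplings at which there is no such line. Eliasson \cite{E2} showed that repeated resonances make generic analytic $\mathrm{SO}(3)$ cocycles near constants ergodic; see also \cite{Ka}. We use this mechanism, but we cannot choose the perturbations, since only one real parameter is available. A Wronskian argument, of the kind used by Puig \cite{P} to open spectral gaps, shows that the resonances of our particular family never degenerate.

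Theorem \ref{hyp} adapts known methods. We use Herman's subharmonicity bound \cite{He}, and the observation that a lower bound valid on a small ball of phases yields dynamical bounds for all phases once every orbit enters the ball quickly \cite{JL,DT,HJ}.

Section 2 contains notation and tools. In Section 3 we state five key lemmas and deduce both theorems from them. These lemmas are proved in Sections 4--7. The appendix contains the proof of a normal form lemma.

\section{Preparation}

\subsection{Notation}
We write $e(t)=e^{2\pi it}$, $\sigma_\pm=\frac12(\sigma_1\pm i\sigma_2)$ and $\be_j=i\sigma_j$. The matrices $\be_1,\be_2,\be_3$ are an orthonormal basis of $\su$ for the conjugation invariant inner product $\langle a,b\rangle=-\frac12\operatorname{tr}(ab)$. Put
\[
R_\rho=\operatorname{diag}(e(\rho),e(-\rho))=\exp(2\pi\rho\,\be_3).
\]
Note that $\beta^2=2I$ and $\beta\sigma_1=I+i\sigma_3=\sqrt2R_{1/8}$. Throughout,
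\[
\omega=2\alpha,\qquad\rho_*=\tfrac18-\tfrac\alpha2,\qquad F^+(\varphi)=F(\varphi+\omega).
\]
For a matrix function $F(\varphi)=\sum_kF_ke(k\varphi)$ we use the submultiplicative norms
\[
|F|_h=\sum_k\|F_k\|e^{2\pi h|k|}.
\]
A traceless $2\times2$ function is called \emph{real} if it maps $\T$ into $\su$.

\subsection{Rational approximation}
Let $\alpha\in DC(\gamma,\tau)$. Then $\omega$ is also Diophantine. We need two classical facts.

\begin{lemma}\label{classical}
\begin{enumerate}
\item There is $C=C(\gamma,\tau)$ such that every interval of length $\varepsilon<1$ in $\T$ contains one of any $\lceil C\varepsilon^{-\tau}\rceil$ consecutive points of any orbit $x+n\alpha$.
\item For every $\rho\in\R$ there are infinitely many $m\ge1$ with $\|m\omega-\rho\|_\T\le3/m$.
\end{enumerate}
\end{lemma}

For (1), let $q_j$ be the first continued fraction denominator of $\alpha$ exceeding $4/\varepsilon$. Any $q_j$ consecutive points of an orbit meet the interval, and $q_j\le\gamma^{-1}q_{j-1}^\tau$. Part (2) is \cite[Theorem 440]{HW}.

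We say that $\rho$ is \emph{nonresonant} if for some $\gamma_0>0$ and $\tau_0\ge1$
\[
\|2\rho-k\alpha\|_\T\ge\gamma_0(1+|k|)^{-\tau_0}\quad\text{for all }k\in\Z .
\]
Let $\gamma'=8^{-\tau}\gamma/4$ and
\[
\cD=\{\rho\in\R:\ \|2\rho-k\alpha\|_\T\ge\tfrac12\gamma'|k|^{-2\tau-1}\text{ for all }k\ne0\}.
\]
Every $\rho\in\cD$ with $2\rho\notin\Z$ is nonresonant.

\begin{lemma}\label{dens}
If $\rho'\in\{0,\rho_*\}$, then $\mathrm{Leb}([\rho'-\varepsilon,\rho'+\varepsilon]\setminus\cD)=O(\varepsilon^2)$ as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
In both cases $\|2\rho'-k\alpha\|_\T\ge\gamma'|k|^{-\tau}$ for $k\ne0$. For $\rho_*$ this follows on multiplying $2\rho_*-k\alpha=\frac14-(k+1)\alpha$ by $4$, the case $k=-1$ being trivial. So a point of the interval can violate the $k$-th condition in the definition of $\cD$ only if $|k|^\tau\ge\gamma'/(4\varepsilon)$. The sum of $|k|^{-2\tau-1}$ over these $k$ is $O(\varepsilon^2)$.
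\end{proof}

\subsection{Transfer matrices and Lyapunov exponents}
Let
\[
M(x,E)=\begin{pmatrix}E-\lambda V(x)&-I\\ I&0\end{pmatrix},\qquad M_n(x,E)=M(x+n\alpha,E)\cdots M(x+\alpha,E).
\]
The Lyapunov exponents are defined by
\begin{equation}\label{lyap}
L_1(E)+\dots+L_j(E)=\lim_{n\to\infty}\frac1n\int_\T\ln\|{\textstyle\bigwedge^j}M_n(x,E)\|\,dx .
\end{equation}
Let $H_J(x)$ be the restriction of $H_{\lambda,\alpha,x}$ to an interval $J\subset\Z$, and let
\[
\Delta_n(x,z)=\det(H_{[1,n]}(x)-z).
\]
The determinant of the upper left $4\times4$ block of $M_n(x,E)$ is $\Delta_n(x,E)$. Hence
\begin{equation}\label{minor}
|\Delta_n(x,E)|\le\|{\textstyle\bigwedge^4}M_n(x,E)\|.
\end{equation}

\subsection{A change of gauge}
For $x\in\R$ let $O(x)=\exp(i\pi x\sigma_2)\otimes I$. Conjugation by $\exp(i\pi x\sigma_2)$ fixes $\sigma_2$ and sends $\sigma_1$ to $\sigma_1\cos2\pi x+\sigma_3\sin2\pi x$. Therefore, in block form with respect to the first factor of $\C^2\otimes\C^2$,
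\[
O(x)^{-1}V(x)O(x)=\begin{pmatrix}0&\sigma_1+e(-x)\beta\\ \sigma_1+e(x)\beta&0\end{pmatrix}.
\]
In particular $\|V(x)\|\le1+\sqrt2$, and $\|H_{\lambda,\alpha,x}\|\le3\lambda$ for $\lambda\ge\lambda_0$.

Put $a=\cos\pi\alpha$ and $b=\sin\pi\alpha>0$. The substitution $\phi_n=O(x+n\alpha)\binom{u_n}{v_n}$, with $u_n,v_n\in\C^2$, turns $H_{\lambda,\alpha,x}$ into the operator
\begin{equation}\label{gauge}
\binom{u_n}{v_n}\longmapsto
\begin{pmatrix}
a(u_{n+1}+u_{n-1})+b(v_{n+1}-v_{n-1})+\lambda(\sigma_1+e(-x-n\alpha)\beta)v_n\\[2pt]
a(v_{n+1}+v_{n-1})-b(u_{n+1}-u_{n-1})+\lambda(\sigma_1+e(x+n\alpha)\beta)u_n
\end{pmatrix}.
\end{equation}

\subsection{An auxiliary cocycle}
For $\eta>0$ define $A_\eta:\T\to\SU$ by
\begin{equation}\label{A}
A_\eta=R_{\rho_*}\frac{I+\eta X}{r_\eta},\qquad
X(\varphi)=\begin{pmatrix}0&1-e(-\varphi)\\ e(\varphi)-1&0\end{pmatrix},\qquad
r_\eta(\varphi)=\sqrt{1+4\eta^2\sin^2\pi\varphi}.
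\end{equation}
The parameter will be $\eta=b/\lambda$. On the real Hilbert space $L^2(\T,\su)$ consider the orthogonal operator
\[
(\mathcal U_\eta f)(\theta)=A_\eta(2\theta)^{-1}f(\theta+\alpha)A_\eta(2\theta),
\]
and let $\Pi_\eta$ be the orthogonal projection onto its fixed vectors. By the mean ergodic theorem,
\[
\|\Pi_\eta f\|=\inf_{N\ge1}\Big\|\frac1N\sum_{k=0}^{N-1}\mathcal U_\eta^kf\Big\|.
\]
Hence $\eta\mapsto\|\Pi_\eta f\|$ is upper semicontinuous for every $f$.

We call $\eta>0$ \emph{regular} if the following two conditions hold.
\begin{itemize}
\item There are an analytic $Z:\T\to\SU$ and a nonresonant $\rho$ with $A_\eta Z=Z^+R_\rho$. We call $\bn=Z\be_3Z^{-1}$ the \emph{axis}.
\item The \emph{twist} $\kappa=\int_\T\langle\bn,A_\eta^{-1}\partial_\eta A_\eta\rangle\,d\varphi$ is nonzero.
\end{itemize}
Let $\eta$ be regular and put $g(\theta)=Z(2\theta)^{-1}f(\theta)Z(2\theta)$. Then $\mathcal U_\eta f=f$ is equivalent to $g(\theta+\alpha)=R_\rho g(\theta)R_\rho^{-1}$. Since $2\rho\notin\alpha\Z+\Z$, Fourier expansion shows that this holds exactly when $g$ is a constant multiple of $\be_3$. So the axis is unique up to sign, and
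\begin{equation}\label{Pi}
\|\Pi_\eta f\|=\Big|\int_\T\langle f(\theta),\bn(2\theta)\rangle\,d\theta\Big|\quad\text{for regular }\eta .
\end{equation}

\subsection{A normal form with counterterms}
For $R\in\SU$ let $\cL_RY=R^{-1}Y^+R-Y$, acting on traceless functions. If $R=UR_\rho U^{-1}$ with $U\in\SU$, then $\cL_R$ is diagonal in the orthogonal basis
\[
e(k\varphi)U\sigma_3U^{-1},\qquad e(k\varphi)U\sigma_\pm U^{-1}\qquad(k\in\Z),
\]
with eigenvalues $e(k\omega)-1$ and $e(k\omega\mp2\rho)-1$.

Let $\cK$ be the span of at most three of these basis elements, and assume that $\cK$ is invariant under $Y\mapsto Y^*$. Let $P$ be the $L^2$-orthogonal projection onto $\cK$. It is bounded by an absolute constant in every norm $|\cdot|_h$. We say that $(R,\cK)$ is \emph{$(\gamma_1,\tau_1)$-admissible} if the eigenvalue of every basis element outside $\cK$ has modulus at least $\gamma_1(1+|k|)^{-\tau_1}$.

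\begin{lemma}\label{NF}
Given $\gamma_1>0$ and $\tau_1\ge1$, there is $C_0$ with the following property. Let $(R,\cK)$ be $(\gamma_1,\tau_1)$-admissible, let $0<h\le1$, and let $F$ be traceless with $|F|_h<h^{2\tau_1}/C_0$. Then there are $\Gamma\in\cK$ and $B:\T\to\mathrm{SL}(2,\C)$ such that
\begin{gather*}
Re^{F-\Gamma}B=B^+R,\\
|B-I|_{h/2}\le C_0h^{-2\tau_1}|F|_h,\qquad|\Gamma-PF|_{h/2}\le C_0h^{-2\tau_1}|F|_h^2 .
\end{gather*}
If $F$ is real, then $\Gamma$ is real and $B$ is $\SU$-valued. The pair $(\Gamma,B)$ is holomorphic in $F$. For fixed $\cK$ it is jointly continuous in $(R,F)$.
\end{lemma}

This is a version of Moser's theorem on modifying terms \cite{M}. We need constants that are uniform in $R$ and $\cK$, so we give the proof in Appendix A.

\section{Key lemmas and proofs of Theorems \ref{hyp} and \ref{main}}

\subsection{Determinants and the proof of Theorem \ref{hyp}}

\begin{lemma}\label{det}
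Let $\lambda\ge\lambda_0$. For all $\alpha$, all $z\in\C$ and all $n\ge1$, the function $\Delta_n(\cdot,z)$ is a trigonometric polynomial of degree at most $2n$, and
\[
\int_\T\ln|\Delta_n(x,z)|\,dx\ge4n\ln\lambda .
\]
\end{lemma}

\begin{lemma}\label{tail}
Let $\lambda\ge\lambda_0$ and $\alpha\in DC(\gamma,\tau)$. There is $C$ such that for all $x$, all $t\ge1$, all integers $\ell\ge1$ and all unit vectors $\phi$ supported at $0$,
\[
\|\mathbf 1_{\{|n|>C\ell^\tau\}}e^{-itH_{\lambda,\alpha,x}}\phi\|\le Ct^2e^{-\ell}.
\]
\end{lemma}

Both lemmas are proved in Section 4.

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $\mu=\max(\lambda,|E|/4)$. Then $\int\ln|\Delta_n(x,E)|\,dx\ge4n\ln\mu$. For $|E|\le4\lambda$ this is Lemma \ref{det}. For $|E|>4\lambda$ it holds because all eigenvalues of $H_{[1,n]}(x)$ lie in $[-3\lambda,3\lambda]$. By (\ref{minor}), $L_1+\dots+L_4\ge4\ln\mu$. Since $\|M(x,E)\|\le7\mu$, we have $L_j\le\ln(7\mu)$ for each $j$. Therefore
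\[
L_4(E)\ge4\ln\mu-3\ln(7\mu)\ge\ln(\lambda/343).
\]

For (2), let $\ell_0=\lceil3\ln t\rceil$. The sites $|n|\le C\ell_0^\tau$ contribute $O((\ln t)^{\tau p})$. By Lemma \ref{tail}, the other sites contribute at most a constant times $\sum_{\ell\ge\ell_0}\ell^{\tau p}t^4e^{-2\ell}$, which is bounded in $t$.
\end{proof}

\subsection{Invariant sections and the proof of Theorem \ref{main}}
In the next three lemmas $\alpha$ is Diophantine. The first one connects the operator with the cocycle (\ref{A}).

\begin{lemma}\label{dual}
Let $\eta=b/\lambda$. If $\Pi_\eta=0$, then $H_{\lambda,\alpha,x}$ has no eigenvalues for any $x$.
\end{lemma}

\begin{lemma}\label{many}
For small $\varepsilon>0$, the closure of the set of regular $\eta$ contains all of $[\varepsilon,2\varepsilon]$ except for a set of measure $O(\varepsilon^2)$.
\end{lemma}

\begin{lemma}\label{res}
Let $\eta_0$ be regular, with axis $\bn_0$. Then there are regular $\eta_j\to\eta_0$ with axes $\bn_j$ such that $\bn_j\to\bn_0/\sqrt2$ weakly in $L^2(\T,\su)$.
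\end{lemma}

These lemmas are proved in Sections 5, 6 and 7.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R$ be the set of $\lambda>\lambda_0$ for which $b/\lambda$ is regular, and let $K_\alpha$ be its closure. Lemma \ref{many} with $\varepsilon=b/(2\Lambda)$ gives (\ref{density}), because $|d\lambda/d\eta|=O(\varepsilon^{-2})$ on $[\varepsilon,2\varepsilon]$. In Lemma \ref{res} we have $\eta_j\ne\eta_0$ for large $j$, since the axis is unique up to sign. So $K_\alpha$ has no isolated points.

\emph{Absence of eigenvalues.} Fix $f\in L^2(\T,\su)$ and an open interval $J$ that meets $\mathcal R$. Let $c$ be the infimum of $\|\Pi_{b/\lambda}f\|$ over $\lambda\in J\cap\mathcal R$. By (\ref{Pi}) and Lemma \ref{res} we have $c\le c/\sqrt2$, so $c=0$. Together with upper semicontinuity, this shows that for every $l\ge1$ the set
\[
\{\lambda\in K_\alpha:\ \|\Pi_{b/\lambda}f\|<1/l\}
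\]
is open and dense in $K_\alpha$. Let $S_\alpha$ be the intersection of these sets over all $l$ and over a countable dense set of $f$. By Baire's theorem it is a dense $G_\delta$ in $K_\alpha$. For $\lambda\in S_\alpha$ we have $\Pi_{b/\lambda}=0$, so by Lemma \ref{dual} there are no eigenvalues for any $x$.

\emph{Absence of absolutely continuous spectrum.} This is a standard consequence of Theorem \ref{hyp}(2), and we recall the argument. Suppose that $H=H_{\lambda,\alpha,x}$ has absolutely continuous spectrum. After shifting $x$ by a multiple of $\alpha$, we find a unit vector $\phi$ supported at $0$ and a Borel set $S$ such that $\psi=\mathbf 1_S(H)\phi$ is nonzero and its spectral measure has a bounded density. By Plancherel's theorem, $\int_\R|\langle\xi,e^{-itH}\psi\rangle|^2dt\le C$ for all unit vectors $\xi$. Hence
\[
\int_\R\|\mathbf 1_{\{|n|\le N\}}e^{-itH}\psi\|^2dt\le CN\qquad(N\ge1).
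\]
On the other hand,
\[
\|\psi\|^2=\langle e^{-itH}\phi,e^{-itH}\psi\rangle\le\|\mathbf 1_{\{|n|\le N\}}e^{-itH}\psi\|+\|\mathbf 1_{\{|n|>N\}}e^{-itH}\phi\|.
\]
Take $N=\sqrt T$ and $t\in[T,2T]$. The last term tends to $0$ uniformly as $T\to\infty$. Thus $T\|\psi\|^4/4\le C\sqrt T$ for large $T$, a contradiction.
\end{proof}

\section{Proofs of Lemmas \ref{det} and \ref{tail}}

\subsection{Proof of Lemma \ref{det}}
We compute the determinant in the gauge (\ref{gauge}), listing all the $u$-variables first. With $w=e(x)$, the restriction to $[1,n]$, minus $z$, is the matrix with $2n\times2n$ blocks
\[
\begin{pmatrix}
aD_0-z&bD_1+\lambda\sigma_1+\lambda w^{-1}\Omega^{-1}\beta\\
-bD_1+\lambda\sigma_1+\lambda w\Omega\beta&aD_0-z
\end{pmatrix}.
\]
Here $D_0$ and $D_1$ are the restrictions of $u\mapsto u_{k+1}+u_{k-1}$ and $u\mapsto u_{k+1}-u_{k-1}$, $\Omega$ is multiplication by $e(k\alpha)$, and $\sigma_1,\beta$ act at each site.

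Each of $w$ and $w^{-1}$ occurs in only $2n$ rows, so the degree is at most $2n$. Divide the last $2n$ rows by $w$ and let $w\to\infty$. Since $\|D_1\|\le2$, the coefficient of $w^{2n}$ has modulus
\[
|\det(\lambda\Omega\beta)|\,|\det(bD_1+\lambda\sigma_1)|\ge(\sqrt2\lambda)^{2n}(\lambda-2)^{2n}\ge\lambda^{4n}.
\]
The function $w^{-2n}\Delta_n$ is a polynomial in $w^{-1}$ with this constant term. Jensen's inequality completes the proof. \qed

\subsection{Proof of Lemma \ref{tail}}
Fix $z\in\C$ with $|z|\le4\lambda$. By Lemma \ref{det}, $\max_x|\Delta_{2\ell}(x,z)|\ge\lambda^{8\ell}$. By Bernstein's inequality for trigonometric polynomials of degree $4\ell$,
\begin{equation}\label{good}
|\Delta_{2\ell}(x',z)|\ge\tfrac12\lambda^{8\ell}
\end{equation}
for all $x'$ in an interval of length $1/(8\pi\ell)$. By Lemma \ref{classical}(1), for every $x$ there is $0\le j\le C\ell^\tau$ such that $x'=x+j\alpha$ satisfies (\ref{good}).

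Let $J=[j+1,j+2\ell]$ and $G_J=(H_J(x)-z)^{-1}$. Let $S$ be multiplication by $\lambda^{k}$, or by $\lambda^{-k}$, on $\ell^2(J,\C^4)$. In both cases
\[
\|S(H_J(x)-z)S^{-1}\|\le(1+\sqrt2)\lambda+4\lambda+\lambda+1\le8\lambda .
\]
An invertible $N\times N$ matrix $Q$ satisfies $\|Q^{-1}\|\le\|Q\|^{N-1}/|\det Q|$. With $N=8\ell$ this gives $\|SG_JS^{-1}\|\le8^{8\ell}/(4\lambda)$, and hence
\[
\|G_J(k,l)\|\le\tfrac14\,8^{8\ell}\lambda^{-|k-l|-1}.
\]
Since $\lambda\ge8^8e$, this is at most $\frac14e^{-\ell}$ when $l$ is an endpoint of $J$ and $k\in\{k_0,k_0+1\}$, where $k_0=j+\ell$.

Now suppose also that $z$ is at distance at least $1/t$ from the spectrum of $H=H_{\lambda,\alpha,x}$. Let $g=(H-z)^{-1}\phi$, so that $\|g\|\le t$. Since $0\notin J$,
\[
g_k=-G_J(k,j+1)g_j-G_J(k,j+2\ell)g_{j+2\ell+1}\qquad(k\in J).
\]
Thus $\|g_{k_0}\|+\|g_{k_0+1}\|\le te^{-\ell}$. The only nonzero entries of $(H-z)\mathbf 1_{\{n>k_0\}}g$ are $g_{k_0+1}$ and $-g_{k_0}$. Therefore $\|\mathbf 1_{\{n>k_0\}}g\|\le t^2e^{-\ell}$. The same argument applies to the left of the origin, and we obtain, uniformly in $z$,
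\[
\|\mathbf 1_{\{|n|>C\ell^\tau\}}(H-z)^{-1}\phi\|\le2t^2e^{-\ell}.
\]
It remains to insert this in
\[
e^{-itH}\phi=-\frac1{2\pi i}\oint e^{-itz}(H-z)^{-1}\phi\,dz,
\]
where the contour is the rectangle with vertices $\pm(3\lambda+1)\pm i/t$. On this contour $|e^{-itz}|\le e$. \qed

\section{Duality. Proof of Lemma \ref{dual}}

Suppose that $(u,v)\ne0$ is an $\ell^2$ eigenvector of (\ref{gauge}) with eigenvalue $E\in\R$. We will construct a nonzero fixed vector of $\mathcal U_\eta$.

Let $\hat u(\theta)=\sum_nu_ne(n\theta)$ and $\hat v(\theta)=\sum_nv_ne(n\theta)$. Put
\[
p(\theta)=\frac{E-2a\cos2\pi\theta}\lambda,\qquad N(\theta)=\sigma_1+2i\eta\sin(2\pi\theta)I,\qquad r=r_\eta(2\theta).
\]
Then $N^*N=r^2I$, and for a.e.\ $\theta$ the eigenvalue equation reads
\begin{align}
p(\theta)\hat u(\theta)&=N(\theta)^*\hat v(\theta)+e(-x)\beta\hat v(\theta-\alpha),\label{d1}\\
p(\theta)\hat v(\theta)&=N(\theta)\hat u(\theta)+e(x)\beta\hat u(\theta+\alpha).\label{d2}
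\end{align}
Set $y=N^*\hat v$, so that $\hat v=Ny/r^2$. We use (\ref{d2}) at $\theta$, (\ref{d1}) at $\theta+\alpha$, and $\beta^{-1}=\beta/2$. Omitting the argument $\theta$, we get
\begin{align*}
e(x)\hat u(\theta+\alpha)&=\beta N\Big(-\frac12\hat u+\frac p{2r^2}y\Big),\\
e(x)y(\theta+\alpha)&=p(\theta+\alpha)\,e(x)\hat u(\theta+\alpha)-\frac1{r^2}\beta Ny .
\end{align*}
So the $2\times2$ matrix $\Psi_0$ with columns $\hat u$ and $y$ satisfies
\[
e(x)\Psi_0(\theta+\alpha)=\beta N\,\Psi_0\,T_0,\qquad
T_0=\begin{pmatrix}-\dfrac12&-\dfrac{p(\theta+\alpha)}2\\[8pt]\dfrac{p(\theta)}{2r^2}&\dfrac{p(\theta)p(\theta+\alpha)-2}{2r^2}\end{pmatrix}.
\]
The matrix $T_0$ is real and $\det T_0=1/(2r^2)$. The left factor $\beta N$ does not involve $E$.

We have $\beta N=\sqrt2R_{1/8}(I+2i\eta\sin(2\pi\theta)\sigma_1)$ and $2i\sin(2\pi\theta)\,R_{\theta/2}^{-1}\sigma_1R_{\theta/2}=X(2\theta)$. Hence
\[
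\beta N(\theta)=\sqrt2\,r\,R_{(\theta+\alpha)/2}\,A_\eta(2\theta)\,R_{\theta/2}^{-1}.
\]
Define $\Psi(\theta)=R_{\theta/2}^{-1}\Psi_0(\theta)$ for $\theta\in\R$, and $T=\sqrt2\,rT_0\in\mathrm{SL}(2,\R)$. Then $\Psi(\theta+1)=-\Psi(\theta)$ and
\begin{equation}\label{factor}
e(x)\Psi(\theta+\alpha)=A_\eta(2\theta)\Psi(\theta)T(\theta).
\end{equation}
The rank of $\Psi$ is $1$-periodic and invariant under the shift by $\alpha$. It is therefore a.e.\ equal to a constant, which is $1$ or $2$.

If the rank is $1$, let $Q(\theta)$ be the orthogonal projection onto the range of $\Psi(\theta)$.

If the rank is $2$, consider the Hermitian matrix $W=\Psi\sigma_2\Psi^*$, which has negative determinant. Since $T\sigma_2T^*=\sigma_2$ for $T\in\mathrm{SL}(2,\R)$, (\ref{factor}) gives $W(\theta+\alpha)=A_\eta(2\theta)W(\theta)A_\eta(2\theta)^{-1}$. Let $Q(\theta)$ be the orthogonal projection onto the positive eigenspace of $W(\theta)$.

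In both cases $Q$ is measurable, $1$-periodic and of rank one, and
\[
Q(\theta+\alpha)=A_\eta(2\theta)Q(\theta)A_\eta(2\theta)^{-1}.
\]
Thus $i(2Q-I)$ is a nonzero fixed vector of $\mathcal U_\eta$, and $\Pi_\eta\ne0$. \qed

\section{Small $\eta$. Proof of Lemma \ref{many}}

In this section constants depend only on $\alpha$.

\subsection{Removing the first order term}
Write $X=f\sigma_+-\bar f\sigma_-$ with $f(\varphi)=1-e(-\varphi)$. Since $X^2=-|f|^2I$ and $r_\eta^2=1+\eta^2|f|^2$, we have in the norm $|\cdot|_1$
\[
A_\eta=R_{\rho_*}\exp(\eta X+O(\eta^3)),\qquad A_\eta^{-1}\partial_\eta A_\eta=X+O(\eta^2).
\]
The equation $\cL_{R_{\rho_*}}Y=X$ has the real solution $Y=g\sigma_+-\bar g\sigma_-$, where
\[
g(\varphi)=\frac1{e(\alpha-\frac14)-1}-\frac{e(-\varphi)}{e(-\alpha-\frac14)-1}.
\]
Put $\tilde A_\eta=e^{-\eta Y^+}A_\eta e^{\eta Y}$. Since $R_{\rho_*}^{-1}Y^+R_{\rho_*}=X+Y$,
\begin{equation}\label{second}
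\tilde A_\eta=R_{\rho_*}e^{-\eta(X+Y)}e^{\eta X+O(\eta^3)}e^{\eta Y}=R_{\rho_*}\exp(\eta^2X_2+O(\eta^3)),
\end{equation}
where $X_2=\frac12[X,Y]=\operatorname{Im}(\bar fg)\,\be_3$ and the remainder is analytic in $\eta$. Using $\operatorname{Im}(e(t)-1)^{-1}=-\frac12\cot\pi t$, we find $\int_\T X_2=\kappa_0\be_3$ with
\[
\kappa_0=\tfrac12\cot\pi(\tfrac14-\alpha)+\tfrac12\cot\pi(\tfrac14+\alpha)=\frac1{\cos2\pi\alpha}\ne0 .
\]

\subsection{Construction of regular parameters}
For $t\in[\varepsilon^2,4\varepsilon^2]$ put $\rho(t)=\rho_*+\kappa_0t/(2\pi)$. Suppose that $\rho(t)\in\cD$. Since $2\rho_*\notin\Z$, for small $\varepsilon$ the number $\rho(t)$ is nonresonant, and the pair $(R_{\rho(t)},\C\sigma_3)$ is admissible with constants depending only on $\alpha$.

For $\eta\in[\varepsilon,2\varepsilon]$ write $\tilde A_\eta=R_{\rho(t)}e^F$. By (\ref{second}), $F=\eta^2X_2-\kappa_0t\,\be_3+O(\varepsilon^3)$. Lemma \ref{NF} gives $B=I+O(\varepsilon^2)$ and a real counterterm
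\[
\Gamma=\big(\kappa_0(\eta^2-t)+O(\varepsilon^3)\big)\be_3,
\]
continuous in $\eta$. Let $C_1$ be large and
\[
\mathcal T=\{t\in[\varepsilon^2+C_1\varepsilon^3,\,4\varepsilon^2-C_1\varepsilon^3]:\ \rho(t)\in\cD\}.
\]
By Lemma \ref{dens}, $\mathrm{Leb}(\mathcal T)\ge3\varepsilon^2-O(\varepsilon^3)$. For $t\in\mathcal T$ the coefficient of $\be_3$ in $\Gamma$ has opposite signs at $\eta=\varepsilon$ and $\eta=2\varepsilon$. Choose a zero $\eta=\eta(t)$. At this parameter
\[
\tilde A_\eta B=B^+R_{\rho(t)},\qquad\text{so}\qquad A_\eta Z=Z^+R_{\rho(t)}\quad\text{with }Z=e^{\eta Y}B .
\]
The axis is $\bn=\be_3+\eta[Y,\be_3]+O(\varepsilon^2)$. Since $\langle\be_3,X\rangle=0$, the twist is
\[
\kappa=\eta\int_\T\langle[Y,\be_3],X\rangle+O(\varepsilon^2)=\eta\int_\T\langle\be_3,[X,Y]\rangle+O(\varepsilon^2)=2\kappa_0\eta+O(\varepsilon^2)\ne0 .
\]
Hence $\eta(t)$ is regular.

\subsection{The measure estimate}
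Let $t,t'\in\mathcal T$, $\eta=\eta(t)$ and $\eta'=\eta(t')$. Let $\xi,\xi'$ be the first columns of the corresponding matrices $B$. Both are $\binom10+O(\varepsilon^2)$. We have $\tilde A_\eta\xi=e(\rho(t))\xi^+$, and likewise for $\xi'$. Consequently
\[
\big(e(\rho(t)-\rho(t'))-1\big)\int_\T\xi'^*\xi=\int_\T\xi'^*\big(\tilde A_{\eta'}^{-1}\tilde A_\eta-I\big)\xi .
\]
The left side is $i\kappa_0(t-t')(1+O(\varepsilon))$. By (\ref{second}),
\[
\tilde A_{\eta'}^{-1}\tilde A_\eta-I=(\eta^2-\eta'^2)(X_2+O(\varepsilon)),
\]
so the right side is $i\kappa_0(\eta^2-\eta'^2)(1+O(\varepsilon))$. Thus
\[
|t-t'|\le(1+C\varepsilon)\,|\eta(t)^2-\eta(t')^2| .
\]
It follows that $\{\eta(t)^2:t\in\mathcal T\}$ has outer measure at least $3\varepsilon^2-O(\varepsilon^3)$. Its closure therefore omits only measure $O(\varepsilon^3)$ from $[\varepsilon^2,4\varepsilon^2]$. Taking square roots proves the lemma. \qed

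\section{Passing through a resonance. Proof of Lemma \ref{res}}

\subsection{Preparation. Exact resonances do not occur}

\begin{lemma}\label{wronskian}
Let $\eta>0$ and $m\in\Z$. There is no analytic $Z:\T\to\SU$ with $A_\eta Z=Z^+R_{m\omega}$.
\end{lemma}

\begin{proof}
Suppose that $Z$ exists, with columns $Z_1,Z_2$. Let $c=\int_\T\ln r_\eta$. Since $\omega$ is Diophantine, there is an analytic $g$ with $g^+-g=\ln r_\eta-c$. The linearly independent analytic functions
\[
\xi=e^gZ_1\qquad\text{and}\qquad\xi=e(-2m\varphi)e^gZ_2
\]
then solve the same equation
\[
(I+\eta X)\xi=zR_{\rho_*}^{-1}\xi^+,\qquad z=e^ce(m\omega).
\]
Let $p_k,q_k$ be the Fourier coefficients of the two components of a solution. The equation becomes
\begin{align*}
p_k+\eta(q_k-q_{k+1})&=ze(k\omega-\rho_*)p_k,\\
q_k+\eta(p_{k-1}-p_k)&=ze(k\omega+\rho_*)q_k .
\end{align*}
Put $c_{2k}=q_k$ and $c_{2k+1}=p_k$. As $\eta\ne0$, this is a scalar recurrence $c_{j+1}=a_jc_j+c_{j-1}$. The Wronskian of two of its solutions has constant modulus. So any two solutions that tend to zero are proportional, a contradiction.
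\end{proof}

\subsection{Locating the resonance}
Let $Z$, $\rho_0$, $\bn_0$ and $\kappa\ne0$ be the data of the regular parameter $\eta_0$. From now on constants may depend on these data and on $\alpha$, but not on the large integer $m$ chosen below.

For a small fixed $h\in(0,1]$ and complex $s$ near $0$ we have, holomorphically in $s$ with respect to the norm $|\cdot|_h$,
\[
(Z^+)^{-1}A_{\eta_0+s}Z=R_{\rho_0}\exp(sX_0+O(s^2)),\qquad X_0=Z^{-1}\big(A_\eta^{-1}\partial_\eta A_\eta\big)\big|_{\eta=\eta_0}Z .
\]
By the definition of the twist, $\int_\T\langle\be_3,X_0\rangle=\kappa$.

Using Lemma \ref{classical}(2), take a large $m$ with $\rho_0\equiv m\omega+\zeta\pmod1$ and $|\zeta|\le3/m$. On the disc $|s|<100/(|\kappa|m)$ we can write
\begin{equation}\label{Fs}
(Z^+)^{-1}A_{\eta_0+s}Z=R_{m\omega}e^{F_s},\qquad F_s=2\pi\zeta\,\be_3+sX_0+O(m^{-2}).
\end{equation}
Let $\cK$ be the span of $\sigma_3$ and $e(\pm2m\varphi)\sigma_\pm$. Equivalently,
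\[
\cK=\{R_{m\varphi}wR_{m\varphi}^{-1}:\ w\in\mathfrak{sl}(2,\C)\}.
\]

We claim that $(R_{m\omega},\cK)$ is admissible with constants independent of $m$. The $\sigma_3$ modes are controlled by the Diophantine condition. By symmetry it remains to bound $\|(k-2m)\omega\|_\T$ from below for $k\ne2m$. Since $\rho_0$ is nonresonant, $\|k\omega-2\rho_0\|_\T\ge c(1+|k|)^{-\tau_0}$. There are two cases.
\begin{itemize}
\item If $\|k\omega-2\rho_0\|_\T\ge12/m$, then $\|(k-2m)\omega\|_\T\ge\frac12\|k\omega-2\rho_0\|_\T$.
\item Otherwise $m\le C(1+|k|)^{\tau_0}$, and so $\|(k-2m)\omega\|_\T\ge c(|k|+2m)^{-\tau}\ge c'(1+|k|)^{-\tau\tau_0}$.
\end{itemize}
This proves the claim.

Lemma \ref{NF} now gives $B_s$ and $\Gamma_s=R_{m\varphi}w(s)R_{m\varphi}^{-1}$, holomorphic on the disc, with
\begin{equation}\label{NF1}
R_{m\omega}e^{F_s-\Gamma_s}B_s=B_s^+R_{m\omega},\qquad|B_s-I|_{h/2}=O(1/m).
\end{equation}
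Write $w=w_1\be_1+w_2\be_2+w_3\be_3$. The $w_j$ are real for real $s$. The coefficients $w_1,w_2$ enter $\Gamma_s$ in the Fourier modes $\pm2m$. So the estimates of Lemma \ref{NF} give
\[
w_3(s)=2\pi\zeta+\kappa s+O(m^{-2}),\qquad|w_1(s)|+|w_2(s)|\le Ce^{-2\pi hm}.
\]
Hence $w_3$ has a real zero $s_*$ with $|s_*|\le20/(|\kappa|m)$. By Cauchy's estimate,
\begin{equation}\label{wprime}
w'(s)=\kappa\be_3+O(1/m)\qquad\text{for }|s|\le50/(|\kappa|m).
\end{equation}

Put $\delta=\|w(s_*)\|$. If $\delta=0$, then (\ref{Fs}) and (\ref{NF1}) show that $ZB_{s_*}$ conjugates $A_{\eta_0+s_*}$ to $R_{m\omega}$. This contradicts Lemma \ref{wronskian}. Therefore
\begin{equation}\label{delta}
0<\delta\le Ce^{-2\pi hm}.
\end{equation}
No quantitative lower bound on $\delta$ will be needed.

The vector $\ba_*=w(s_*)/\delta\in\su$ has length one and is orthogonal to $\be_3$. For $y\in[\frac12,\frac32]$ set $s=s(y)=s_*+\delta y/\kappa$. By (\ref{wprime}),
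\begin{equation}\label{wy}
w(s(y))=\delta\big(\ba_*+y\be_3+O(1/m)\big).
\end{equation}

\subsection{The rotating frame}
Let $s=s(y)$ and $Z_y=ZB_sR_{m\varphi}$. By (\ref{NF1}), $R_{m\omega}^{-1}(B_s^+)^{-1}R_{m\omega}=B_s^{-1}e^{\Gamma_s-F_s}$. Together with (\ref{Fs}) this gives
\[
(Z_y^+)^{-1}A_{\eta_0+s}Z_y=R_{m\varphi}^{-1}B_s^{-1}e^{\Gamma_s-F_s}e^{F_s}B_sR_{m\varphi}.
\]
We estimate in the norm $|\cdot|_{1/m}$. In this norm $R_{m\varphi}^{\pm1}=O(1)$ and $\Gamma_s=O(\delta)$, while $F_s$ and $B_s-I$ are $O(1/m)$. Hence $e^{\Gamma_s-F_s}e^{F_s}=I+\Gamma_s+O(\delta/m)$. By (\ref{wy}),
\begin{equation}\label{Gy}
(Z_y^+)^{-1}A_{\eta_0+s(y)}Z_y=e^{G_y},\qquad|G_y-\delta(\ba_*+y\be_3)|_{1/m}=O(\delta/m),
\end{equation}
where $G_y$ is real and continuous in $y$.

\subsection{Reduction with a tilted axis}
By Lemma \ref{dens} there is $\nu\in\cD$ with $2\pi\nu=\sqrt2\,\delta+O(\delta^2)$. Since $0<2\nu<1$, it is nonresonant.

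For a unit vector $\ba\in\su$ let $R^{\ba}=\exp(2\pi\nu\ba)$. This matrix is conjugate to $R_\nu$ in $\SU$. Let $\cK_0$ be the space of constant traceless matrices. The pair $(R^{\ba},\cK_0)$ is admissible with constants depending only on $\alpha$, because the conditions involve only the modes $k\ne0$.

Write $e^{G_y}=R^{\ba}e^{F}$, so that $F=G_y-2\pi\nu\ba+O(\delta^2)$ and $|F|_{1/m}=O(\delta)$. By (\ref{delta}), $\delta$ is smaller than any fixed negative power of $m$. So Lemma \ref{NF} applies with $1/m$ in place of $h$. It gives an $\SU$-valued $B'=I+O(1/m)$ and a constant counterterm
\[
\Gamma'(y,\ba)=\delta\big(\Phi(y,\ba)+O(1/m)\big)\in\su,\qquad\Phi(y,\ba)=\ba_*+y\be_3-\sqrt2\,\ba,
\]
which is continuous in $(y,\ba)$.

The map $\Phi:\R\times S^2\to\su$ vanishes at $(1,\ba_0)$, where $\ba_0=(\ba_*+\be_3)/\sqrt2$. Its differential there is invertible, since $\be_3$ is not orthogonal to $\ba_0$. So $\Phi$ has a Lipschitz local inverse on a ball about $0$. The radius of this ball and the Lipschitz constant do not depend on $m$, because different vectors $\ba_*$ differ by a rotation about $\be_3$. The map
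\[
\xi\longmapsto\xi-\delta^{-1}\Gamma'(\Phi^{-1}(\xi))
\]
is continuous and $O(1/m)$ on this ball. By Brouwer's theorem it has a fixed point of size $O(1/m)$. Hence there are
\[
y=1+O(1/m),\qquad\ba=\ba_0+O(1/m)\qquad\text{with}\quad\Gamma'(y,\ba)=0 .
\]
For these values $e^{G_y}B'=(B')^+R^{\ba}$.

Choose a constant $U\in\SU$ with $U\be_3U^{-1}=\ba$. Put $\eta^{(m)}=\eta_0+s(y)$ and $Z^{(m)}=Z_yB'U$. Then $\eta^{(m)}=\eta_0+O(1/m)$, the map $Z^{(m)}:\T\to\SU$ is analytic, and by (\ref{Gy})
\[
A_{\eta^{(m)}}Z^{(m)}=(Z^{(m)})^+R_\nu .
\]
Uniformly on $\T$, the corresponding axis is
\[
\bn^{(m)}=ZR_{m\varphi}\ba_0R_{m\varphi}^{-1}Z^{-1}+O(1/m)=\frac{\bn_0}{\sqrt2}+\frac1{\sqrt2}ZR_{m\varphi}\ba_*R_{m\varphi}^{-1}Z^{-1}+O(1/m).
\]
Since $\ba_*$ is off-diagonal, the middle term is a combination, with bounded coefficients, of the functions $e(\pm2m\varphi)Z\sigma_\pm Z^{-1}$. By the Riemann--Lebesgue lemma it tends weakly to $0$. Thus $\bn^{(m)}\to\bn_0/\sqrt2$ weakly as $m\to\infty$ along the sequence given by Lemma \ref{classical}(2).

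Finally, $A_\eta^{-1}\partial_\eta A_\eta$ is continuous in $\eta$, uniformly on $\T$. So the twist at $\eta^{(m)}$ tends to $\kappa/\sqrt2\ne0$, and $\eta^{(m)}$ is regular for all large $m$ in the sequence. This proves Lemma \ref{res}. \qed

\appendix
\section{Proof of Lemma \ref{NF}}

We use Newton's method. Constants depend only on $\gamma_1$ and $\tau_1$. Let $h_j=h(\frac12+2^{-j-1})$. By admissibility, $\cL_R$ is invertible on the kernel of $P$ with a loss of width:
\begin{equation}\label{inverse}
|\cL_R^{-1}(I-P)G|_{h_{j+1}}\le C(2^j/h)^{\tau_1}|G|_{h_j}.
\end{equation}
Starting from $B_0=I$, $\Gamma_0=0$ and $\cE_0=F$, we construct $B_j$, $\Gamma_j\in\cK$ and traceless $\cE_j$ with
\[
(B_j^+)^{-1}Re^{F-\Gamma_j}B_j=Re^{\cE_j}.
\]
Put $\varepsilon_j=|\cE_j|_{h_j}$. Assume inductively that $|B_j-I|_{h_j}$, $|F-\Gamma_j|_{h_j}$ and $(2^j/h)^{\tau_1}\varepsilon_j$ are below a small constant. Then the linear operator
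\[
K_jG=B_j^{-1}\Big(\int_0^1e^{-t(F-\Gamma_j)}\,G\,e^{t(F-\Gamma_j)}\,dt\Big)B_j
\]
is close to the identity in the norm $|\cdot|_{h_j}$. So $PK_j$ is invertible on $\cK$, with inverse of norm at most $2$. Define
\begin{gather*}
G_j=(PK_j|_{\cK})^{-1}P\cE_j,\qquad Y_j=\cL_R^{-1}(\cE_j-K_jG_j),\\
\Gamma_{j+1}=\Gamma_j+G_j,\qquad B_{j+1}=B_je^{Y_j}.
\end{gather*}
Here $P(\cE_j-K_jG_j)=0$, so $Y_j$ is well defined. By (\ref{inverse}),
\[
|G_j|_{h_j}\le C\varepsilon_j,\qquad|Y_j|_{h_{j+1}}\le C(2^j/h)^{\tau_1}\varepsilon_j .
\]
The formula for the derivative of the exponential gives
\[
e^{\cE_{j+1}}=e^{-R^{-1}Y_j^+R}\,e^{\cE_j}\big(I-K_jG_j+O(\varepsilon_j^2)\big)e^{Y_j}.
\]
The linear terms add up to $\cE_j-K_jG_j-\cL_RY_j=0$. Hence $\varepsilon_{j+1}\le C_2(2^j/h)^{2\tau_1}\varepsilon_j^2$. In other words, the numbers $\vartheta_j=C_2(2^{j+1}/h)^{2\tau_1}\varepsilon_j$ satisfy $\vartheta_{j+1}\le\vartheta_j^2$.

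If $C_0$ is large, then $\vartheta_0$ is small, and we obtain
\[
\sum_{j\ge0}|Y_j|_{h_{j+1}}\le Ch^{-\tau_1}\varepsilon_0,\qquad\sum_{j\ge1}|G_j|_{h_j}\le Ch^{-2\tau_1}\varepsilon_0^2 .
\]
The corresponding bounds on partial sums preserve the inductive assumptions. So $B_j$ and $\Gamma_j$ converge in $|\cdot|_{h/2}$, and their limits solve the required equation. Since $K_0=I+O(\varepsilon_0)$, we have $G_0=PF+O(\varepsilon_0^2)$. This gives the stated estimates.

Every step preserves reality and is holomorphic in $F$. For fixed $\cK$, every step is also continuous in $(R,F)$. Indeed, $\cL_R^{-1}(I-P)$ is continuous in $R$ on each Fourier mode, and the high modes contribute uniformly little to its norm as a map from $|\cdot|_{h_j}$ to $|\cdot|_{h_{j+1}}$. The convergence is uniform, so these properties pass to the limit. \qed

\end{document}
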